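\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfc}{\mathsf c}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Khintchine's theorem and surface diffeomorphisms]{Khintchine's theorem and invariant measures of surface diffeomorphisms}
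\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Khintchine's theorem, for convergence and for divergence, for every ergodic equilibrium state of positive entropy of a H\"older potential of a $C^2$ surface diffeomorphism. The result holds in every chart and needs no assumption of uniform hyperbolicity, large dimension or self-similarity. We also prove that every ergodic measure of positive entropy of such a diffeomorphism gives zero mass to the badly approximable points. Both results rest on an exponential equidistribution theorem, in the space of lattices, for nonlinear images of product measures.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Khintchine's theorem and smooth dynamics}

Throughout, $d\ge2$ and $\psi:\N\to(0,1)$ is non-increasing. A point $y\in\R^d$ is \emph{$\psi$-approximable} if $\|qy+p\|_\infty<\psi(q)$ for infinitely many $(q,p)\in\N\times\Z^d$. It is \emph{dually $\psi$-approximable} if $|a_0-a\cdot y|<\psi(\|a\|_\infty)$ for infinitely many $(a_0,a)\in\Z\times(\Z^d\setminus\{0\})$. It is \emph{badly approximable} if $q^{1/d}\|qy+p\|_\infty$ is bounded away from zero.

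\medskip
\noindent\textbf{The Khintchine--Groshev theorem:} \emph{With respect to Lebesgue measure, the set of $\psi$-approximable points is null if $\sum\psi(q)^d$ converges, and has full measure otherwise. The same holds for dually $\psi$-approximable points and the series $\sum q^{d-1}\psi(q)$.}
\medskip

A measure for which both assertions hold for all $\psi$ will be said to be \emph{of Khintchine type}. Kleinbock, Lindenstrauss and Weiss \cite[Question~10.1]{KLW} asked for theorems of this kind for fractal measures. Das, Fishman, Simmons and Urba\'nski \cite{DFSU} began a systematic Diophantine study of measures that come from dynamical systems. We consider the following instance of these questions.

\begin{problem}\label{P}
Let $f$ be a diffeomorphism of a surface and $\mu$ an equilibrium state of positive entropy. Decide whether $\mu$, read in a chart, is of Khintchine type.
\end{problem}

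Here an \emph{equilibrium state} is an invariant probability measure maximising $h_\mu(f)+\int U\,d\mu$ for some H\"older function $U$, where $h_\mu(f)$ is the entropy. The case $U=0$ gives the measures of maximal entropy.

For \textbf{general dynamical measures}, the known results concern extremality, that is, the convergence case for power functions $\psi$. By \cite{DFSU}, the measures in Problem~\ref{P} are extremal when their dimension exceeds~$1$.

For \textbf{self-similar measures} much more is known. Badly approximable points were shown to be null in \cite{EFS,SW}. Khalil and Luethi \cite{KL} proved Khintchine's theorem for rational self-similar measures of large dimension, and B\'enard, He and Zhang \cite{BHZ} for all irreducible self-similar measures. Recently Zhang \cite{Zh} treated products of self-similar measures on the line, and Shao \cite{Sh} certain nonlinear images of self-similar measures. These proofs turn self-similarity into a random walk on the space of lattices. No such walk is available in Problem~\ref{P}. As far as we know, both halves of the problem were open even for measures of maximal entropy of general nonlinear horseshoes.

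Our main result answers it. Let $M$ be a closed orientable surface, $f:M\to M$ a $C^2$ diffeomorphism, and $\mathbf y:V\to\R^2$ any $C^2$ chart on an open set $V\subset M$.

\begin{theorem}\label{T1}
If $\mu$ is an ergodic equilibrium state of $f$ with $h_\mu(f)>0$, then $\mathbf y_*(\mu|_V)$ is of Khintchine type.
\end{theorem}

The proof also covers the equilibrium states of an infinite basic set, such as a horseshoe. Part of the conclusion needs only positive entropy.

\begin{theorem}\label{T2}
If $\mu$ is any ergodic $f$-invariant probability measure with $h_\mu(f)>0$, then for $\mu$-almost every $p\in V$ the point $\mathbf y(p)$ is not badly approximable.
\end{theorem}

Periodic orbits show that the entropy assumption cannot be dropped. Both theorems fail for expanding maps in dimension one, as the Gauss map on the numbers with partial quotients $1$ and $2$ shows.

\subsection{Nonlinear products and lattices}

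The geometric statement behind Theorem~\ref{T1} holds in all dimensions $d\ge2$. A measure is \emph{exact dimensional} if its local dimension exists and is constant almost everywhere.

\begin{theorem}\label{T3}
Let $\sigma_1,\dots,\sigma_d$ be exact dimensional probability measures on $\R$ of positive dimensions, and let $0<\beta\le1$. The image of $\sigma_1\times\dots\times\sigma_d$ under any $C^{1+\beta}$ diffeomorphism between open subsets of $\R^d$ is of Khintchine type.
\end{theorem}

Let $G=\SL_{d+1}(\R)$, let $X=G/\SL_{d+1}(\Z)$ be the space of unimodular lattices, and let $m_X$ be its invariant probability measure. Coordinates in $\R^{d+1}$ are numbered $0,\dots,d$, and $E_{ij}$ are the matrix units. Put
\[
u(y)=I+\sum_{j=1}^dy_jE_{j0},\qquad g_t=2^{-dt/(d+1)}\diag(1,2^t,\dots,2^t).
\]
We write $\|\varphi\|_{p,l}$ for the $L^p$ Sobolev norm of order $l$ on $X$. By exponential mixing \cite[\S3]{KM}, there are $l\ge1$ and $\kappa>0$ such that for all $g\in G$
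\begin{equation}\label{mix}
\int\varphi(gw)\varphi'(w)\,dm_X(w)-\int\varphi\,dm_X\int\varphi'\,dm_X\ll\|g\|^{-\kappa}\|\varphi\|_{2,l}\|\varphi'\|_{2,l}.
\end{equation}

A probability measure on $[0,1)$ has \emph{uniform dimension} $h$ if, as $r\to0$, every interval of length $r$ has measure at most $r^{h-o(1)}$, and the support is covered by $r^{-h-o(1)}$ such intervals.

\begin{theorem}\label{T4}
Let $\sigma=\sigma_1\times\dots\times\sigma_d$, where $\sigma_j$ has uniform dimension $h_j>0$. Let $\Phi$ be a $C^{1+\beta}$ diffeomorphism defined near $[0,1]^d$, and put $\Lambda_t(x)=g_tu(\Phi(x))\Z^{d+1}$.
\begin{enumerate}
\item[(a)] There is $c>0$ such that
\[
\int\varphi'(\Lambda_{t'}(x))\varphi(\Lambda_t(x))\,d\sigma(x)=\int\varphi'(g_{t'}w)\varphi(g_tw)\,dm_X(w)+O(2^{-ct})
\]
for all integers $0\le t'\le t$, whenever $\|\varphi\|_{\infty,l},\|\varphi'\|_{\infty,l}\le1$ and $\int\varphi\,dm_X=0$.
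\item[(b)] For every compact $\cK\subset X$ there is $c>0$ such that
\[
\sigma\{x:\Lambda_i(x)\in\cK\text{ for all integers }t\le i\le2t\}\ll2^{-ct}.
\]
\end{enumerate}
\end{theorem}

In the proof we read the binary digits of $x_1$ block by block, while keeping $x_2,\dots,x_d$ random. Each block moves the distribution of the lattice by an element of $\SL_2(\R)$. We show that such a move hardly ever lowers the local entropy, averaged over scales. It raises this entropy unless the distribution is already almost uniform along a horospherical subgroup. Points at which almost uniformity is reached form the generic part, and the others form an exponentially small special part.

Splitting the parameter space into generic and special parts by means of an auxiliary diagonal action is a technique of Beresnevich and Yang \cite{BY}. Gaining dimension from a projection theorem and concluding by mixing is the strategy of \cite{BFLM,Ya,BH,BHZ}, and Lemma~\ref{noloss} plays the role of the subcritical estimates of \cite{BH}.

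\subsection{Proof of Theorem~\ref{T3} modulo Theorem~\ref{T4}}\label{sec13}

By Egorov's theorem, each $\sigma_j$ is carried by countably many compact sets on which its normalised restriction has uniform dimension. After subdividing and rescaling, we may therefore assume that $\sigma$ and $\Phi$ are as in Theorem~\ref{T4}. We then follow Kleinbock and Margulis \cite{KM}.

For $0<\varrho\le1$ let $X(\varrho)$ be the set of lattices with a non-zero vector of norm less than $\varrho$. Then $m_X(X(\varrho))\asymp\varrho^{d+1}$ \cite[\S7]{KM}. Convolving the indicator of $X(\varrho/2)$ with a fixed bump function gives $\varphi_\varrho$ with
\[
1_{X(\varrho/4)}\le\varphi_\varrho\le1_{X(\varrho)},\qquad\|\varphi_\varrho\|_{\infty,l}\ll1,\qquad\|\varphi_\varrho\|_{2,l}^2\ll\varrho^{d+1}.
\]
Let $t_j$ be strictly increasing positive integers, let $\varrho_j\in(0,1]$, and put $e_j=\int\varphi_{\varrho_j}dm_X$. Theorem~\ref{T4}(a) with $\varphi'=1$ gives $\int\varphi_{\varrho_j}(\Lambda_{t_j})\,d\sigma=e_j+O(2^{-cj})$. Together with \eqref{mix}, it also gives, for some $c>0$,
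\[
\int\Big(\sum_{j\le J}\big(\varphi_{\varrho_j}(\Lambda_{t_j})-e_j\big)\Big)^2d\sigma\ll\sum_{i\le j\le J}\big(2^{-c(j-i)}\sqrt{e_ie_j}+2^{-cj}\big)\ll1+\sum_{j\le J}e_j.
\]
By the Borel--Cantelli lemma and Chebyshev's inequality, for $\sigma$-almost all $x$,
\begin{equation}\label{BC}
\Lambda_{t_j}(x)\in X(\varrho_j)\text{ infinitely often}\iff\sum\varrho_j^{d+1}=\infty.
\end{equation}

Now let $y=\Phi(x)$, $t_j=\lfloor\log_2(2^j/\psi(2^j))\rfloor$ and $\varrho_j^{d+1}=2^j\psi(2^j)^d$. The series $\sum\varrho_j^{d+1}$ and $\sum\psi(q)^d$ converge or diverge together. Let $C$ be a large constant. A solution of $\|qy+p\|_\infty<\psi(q)$ with $2^j\le q<2^{j+1}$ puts $\Lambda_{t_j}(x)$ in $X(C\varrho_j)$, so \eqref{BC} proves the convergence case.

In the divergence case, \eqref{BC} shows that almost surely $\Lambda_{t_j}(x)\in X(\min(1,\varrho_j)/C)$ infinitely often. Each such $j$ gives $(q,p)\ne0$ with $0\le q\le2^j$ and $\|qy+p\|_\infty<\psi(2^j)$, and $q\neq0$ because $\psi<1$. Moreover $\|qy+p\|_\infty\to0$ along these solutions. So either infinitely many of them are distinct or $y$ is rational, and in both cases $y$ is $\psi$-approximable.

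For dual approximation the argument is the same, with $X(\varrho)$ defined through the dual lattice and $\varrho_j^{d+1}=2^{dj}\psi(2^j)$. Indeed, the dual of $\Lambda_t(x)$ consists of the vectors $2^{dt/(d+1)}(a_0-a\cdot y,\,2^{-t}a)$. \qed

\section{Applications to surface diffeomorphisms}

\subsection{Known results}

Let $\mu$ be ergodic with $h_\mu(f)>0$. By Ruelle's inequality its Lyapunov exponents are $\chi>0>-\chi'$. Put $h_1=h_\mu(f)/\chi$ and $h_2=h_\mu(f)/\chi'$. We use three facts.

\smallskip
\noindent\textbf{Lyapunov charts} \cite[\S8.1]{LY}. For small $\varepsilon>0$ there are a measurable function $b\ge1$ with $b(f^{\pm1}p)\le e^\varepsilon b(p)$ and, for almost every $p$, a chart $\Psi_p=\exp_p\circ L_p$ on the square of radius $1/b(p)$. Here $L_p$ is linear, $\|L_p\|\ll1$ and $\|L_p^{-1}\|\le b(p)$. The map $F_p=\Psi_{fp}^{-1}f\Psi_p$ satisfies
\begin{gather*}
DF_p(0)=\diag(A,B),\qquad\big|\ln|A|-\chi\big|\le\varepsilon,\qquad\big|\ln|B|+\chi'\big|\le\varepsilon,\\
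\|DF_p-DF_p(0)\|\le\varepsilon,\qquad\operatorname{Lip}(DF_p)\le b(p),
\end{gather*}
and similarly for its inverse. In these charts the local stable manifold $W^s(p)$ is a graph of slope $O(\varepsilon)$ over the vertical axis, contracted by a factor $e^{-\chi'+O(\varepsilon)}$ at each step.

\smallskip
\noindent\textbf{Dimensions} \cite{Yo,LY}. The measure $\mu$ is exact dimensional, of dimension $h_1+h_2$. Its conditional measures on unstable and stable manifolds are exact dimensional, of dimensions $h_1$ and $h_2$ respectively.

\smallskip
\noindent\textbf{Coding} \cite{Sa,BS}; see also \cite[\S3]{LLS}. If $\mu$ is an equilibrium state, there are a two-sided countable Markov shift $\Sigma$, a H\"older map $\pi:\Sigma\to M$ intertwining the shift with $f$, and an invariant measure $\hat\mu$ with $\pi_*\hat\mu=\mu$. On each cylinder fixing the coordinate $0$, the measure $\hat\mu$ is equivalent to the product of a measure on pasts and a measure on futures. For basic sets this is classical \cite{Bow}.

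\subsection{Straightening the invariant manifolds}

For uniformly hyperbolic sets, parts (i) and (ii) below express the familiar regularity of codimension one holonomies, see \cite{HP}. We give a proof in the non-uniform case.

\begin{proposition}\label{straight}
Let $\mu$ be ergodic with $h_\mu(f)>0$ and let $0<\kappa_0\le\chi'/2$. Up to a null set, $V$ is a union of countably many compact sets $K$ of positive measure with the following properties.
\begin{enumerate}
\item[(i)] For some $\beta>0$ there is a $C^{1+\beta}$ diffeomorphism $\Theta=(\theta_1,\theta_2)$ from a neighbourhood of $K$ in $V$ onto a neighbourhood of $[0,1]^2$, with $\Theta(K)\subset(0,1)^2$.
\item[(ii)] There is $r_0>0$ such that, for $p,p'\in K$, the bound $\dist(f^np,f^np')\le r_0e^{-\kappa_0|n|}$ for all $n\ge0$ implies $\theta_1(p)=\theta_1(p')$. The same bound for all $n\le0$ implies $\theta_2(p)=\theta_2(p')$.
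\item[(iii)] The measure $\mu_K=\Theta_*(\mu|_K)/\mu(K)$ gives mass at most $r^{h_1+h_2-o(1)}$ to squares of side $r$. Its marginals $\sigma_1,\sigma_2$ have uniform dimensions $h_1,h_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\varepsilon$ small in terms of $\chi,\chi',\kappa_0$. By Lusin's theorem it is enough to treat a compact set $K$ on which $b$ is bounded and $L_p$ is continuous, lying in an arbitrarily small neighbourhood of a point $p_0\in K$. We use $\Psi_{p_0}$ as coordinates. For $p\in K$, the curve $W^s(p)$ meets the horizontal axis near $0$ at one point $q=(\theta_1(p),0)$. We first show that $\theta_1$ is $C^{1+\beta}$ on $K$ in the sense of Whitney.

Let $p,p'\in K$ be distinct, with corresponding points $q,q'$. Put $\delta=|p-p'|+|q-q'|$ and choose $n$ with $e^{-(\chi+\chi'/2)n}\asymp\delta$. Let $G_k=\Psi_{f^kp}^{-1}f^k$. The balls of radius $\delta$ about $p$ and $q$ stay in the charts along the orbit of $p$ up to time $n$. On these balls the chain rule gives $\operatorname{Lip}(DG_n)\ll e^{(2\chi+O(\varepsilon))n}$. Both $G_n(p)-G_n(q)$ and $G_n(p')-G_n(q')$ are $\ll e^{(-\chi'+O(\varepsilon))n}$. By Taylor's formula,
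\begin{equation}\label{taylor}
DG_n(q)(q'-q)-DG_n(p)(p'-p)\ll e^{(-\chi'+O(\varepsilon))n}.
\end{equation}

Write $DF_{f^kp}(0)=\diag(A_k,B_k)$ and $M_k(z)=DG_k(z)/(A_0\cdots A_{k-1})$. For $z\in\{p,q\}$,
\[
M_{k+1}(z)=\big(\diag(1,B_k/A_k)+O(|z-p|e^{-\chi'k/2})\big)M_k(z),\qquad|B_k/A_k|\le e^{-\chi'}.
\]
Hence the second row of $M_k(z)$ is $O(e^{-\chi'k/2})$, and the first row is $\xi_z+O(e^{-\chi'k/2})$ for a covector $\xi_z$ close to $(1,0)$. Put $\Omega(p)=\xi_p/\xi_q(e_1)$. Dividing \eqref{taylor} by $A_0\cdots A_{n-1}$ gives, for some $\beta>0$,
\[
\theta_1(p')-\theta_1(p)=\Omega(p)(p'-p)+O(\delta^{1+\beta}).
\]
Since $\delta$ is small, this also shows that $\delta\ll|p-p'|$.

Next, embed $M$ in a Euclidean space. For a unit vector $v$ and $z\in\{p,q\}$ we have
\[
Df^k(z)v=A_0\cdots A_{k-1}\big(\xi_z(v)L_{f^kp}e_1+O(e^{-\chi'k/2})\big),\qquad|L_{f^kp}e_1|\gg e^{-\varepsilon k}.
\]
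Therefore
\[
\Omega(p)v=\frac{\langle Df^k(p)v,Df^k(q)e_1\rangle}{|Df^k(q)e_1|^2}+O(e^{-\chi'k/3}).
\]
The quotient is a function of $(p,q)$ with Lipschitz constant $e^{O(k)}$. Taking $k$ to be a small multiple of $\ln(1/\delta)$ shows that $\Omega$ is H\"older continuous on $K$.

Define $\theta_2$ in the same way from $f^{-1}$ and the vertical axis. By Whitney's extension theorem \cite[Ch.~VI]{St}, $\Theta$ extends to a $C^{1+\beta}$ map, for a possibly smaller $\beta$. Its derivative on $K$ is close to the identity. The inverse function theorem gives (i), after subdividing $K$ and rescaling the coordinates.

Under the first hypothesis of (ii), with $r_0$ small, the forward orbits of $q$ and $q'$ stay in the charts along the orbit of $p$ for ever. Their difference lies in the horizontal cone, which is preserved and expanded. Hence $q=q'$. The second assertion is symmetric.

For (iii) we may discard an arbitrarily small proportion of $K$, and then repeat the argument on what was discarded. By Egorov's theorem we can make the local dimension of $\mu$ converge uniformly on $K$. This gives the bound for squares, and shows that $\Theta(K)$ meets at most $r^{-h_1-h_2-o(1)}$ squares of the $r$-grid.

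By (ii), the fibre of $\theta_1|_K$ through $p$ contains all points of $K\cap W^s(p)$ close to $p$. For almost every $p$ this set has positive stable conditional measure, so the fibre has Hausdorff dimension at least $h_2$. By Egorov's theorem again, there is a compact set of values of $\theta_1$, of nearly full measure, whose fibres meet at least $r^{-h_2+o(1)}$ grid squares, uniformly. This set of values is thus covered by $r^{-h_1-o(1)}$ intervals of length $r$. Restrict $K$ accordingly, and do the same for $\theta_2$. Summing the bound for squares along columns and rows now gives the required upper bounds for the marginals.
\end{proof}

\subsection{Proofs of Theorems~\ref{T1} and \ref{T2} modulo Theorem~\ref{T4}}

It suffices to work on one set $K$ from Proposition~\ref{straight}. Put $\sigma=\sigma_1\times\sigma_2$ and $\Phi=\mathbf y\circ\Theta^{-1}$.

\begin{proof}[Proof of Theorem~\ref{T1}]
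Choose $\kappa_0$ so that sequences agreeing in the coordinates $-n,\dots,n$ have $\pi$-images at distance $O(e^{-\kappa_0n})$. Let $C$ be a cylinder fixing these coordinates, with $n$ large. By (ii), on $C\cap\pi^{-1}K$ the function $\theta_1\circ\pi$ depends only on the future, and $\theta_2\circ\pi$ only on the past. So the image of $\hat\mu|_{C\cap\pi^{-1}K}$ under $\Theta\circ\pi$ is absolutely continuous with respect to a product measure. It is then absolutely continuous with respect to the product of its own marginals, and hence with respect to $\sigma$. Summing over $C$, we see that $\mu_K$ is absolutely continuous with respect to $\sigma$. By \S\ref{sec13}, $\Phi_*\sigma$ is of Khintchine type, and therefore so is $\Phi_*\mu_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
If $\Phi(x)$ is badly approximable, then $\Lambda_i(x)$, $i\ge0$, stays in a compact set \cite{Da}. Fix a compact $\cK$. Let $U_t$ be the union of the dyadic squares of side $2^{-2t}$ that contain a point whose trajectory stays in $\cK$. On $U_t$ the lattices $\Lambda_i(x)$ with $i\le2t$ lie in a fixed larger compact set. Thus $\sigma(U_t)\ll2^{-ct}$ by Theorem~\ref{T4}(b).

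The dyadic intervals $I$ of length $2^{-2t}$ with $\sigma_j(I)<2^{-2h_jt-ct/4}$ have total $\sigma_j$-measure at most $2^{-ct/4+o(t)}$. By (iii), a square $Q$ with neither side of this kind satisfies $\mu_K(Q)\le2^{ct/2+o(t)}\sigma(Q)$. Hence $\mu_K(U_t)\to0$.
\end{proof}

\section{Preliminaries}

\subsection{Notation and conventions}

From now on logarithms are to base $2$, and $h=\min h_j$. The letter $C$ denotes a large constant which may change from line to line. Reflecting a coordinate if necessary, we assume that $\det D\Phi>0$. For $\mathbf t\in\R^d$ let $g(\mathbf t)$ be the positive multiple of $\diag(1,2^{t_1},\dots,2^{t_d})$ that lies in $G$.

Let $\g$ be the Lie algebra of $G$ and $D=\dim\g$. Let $B(b)\subset\g$ be the set of matrices with all entries at most $2^{-b}$ in absolute value. For $B\subset\g$ we write $|B|$ for its volume, and $Bz$ for $\exp(B)z$ when $z\in X$. Smoothing indicators in \eqref{mix} gives, for Borel sets $S,S'\subset X$ and $b\ge1$,
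\begin{equation}\label{mix2}
m_X(S\cap g^{-1}S')\le m_X(B(b)S)\,m_X(B(b)S')+O(2^{Cb}\|g\|^{-\kappa}).
\end{equation}

A lattice is \emph{$L$-thick} if its non-zero vectors have length at least $2^{-L/(2d+2)}$. By Minkowski's second theorem, its successive minima then have ratios $O(2^{L/2})$. So if $z$ is $L$-thick, the map $\xi\mapsto\exp(\xi)z$ is injective on $B(L/2+C)$.

A product probability measure $\sigma$ on $[0,1)^d$ is \emph{$(\lambda,n)$-regular} if
\[
2^{-\lambda}|I|^{h_j}\le\sigma_j(I)\le2^\lambda|I|^{h_j}
\]
for all $j$ and all dyadic intervals $I$ with $|I|\ge2^{-n}$ and $\sigma_j(I)>0$. Conditioning on a dyadic cube of side $2^{-k}$ and rescaling gives a $(2\lambda,n-k)$-regular measure.

\begin{lemma}\label{prune}
Let $\sigma$ be as in Theorem~\ref{T4} and $\varepsilon>0$. For large $n$, $\sigma$ is within $O(2^{-\varepsilon n/4})$, in total variation, of an $(\varepsilon n,n)$-regular product measure.
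\end{lemma}

\begin{proof}
From $\sigma_j$ delete, repeatedly, any dyadic interval $I$ with $|I|\ge2^{-n}$ whose remaining mass is positive and less than $2^{-\varepsilon n/2}|I|^{h_j}$. No interval is deleted twice, so the loss is at most $2^{-\varepsilon n/2+o(n)}$. Normalise what remains.
\end{proof}

\subsection{A non-divergence estimate}

We use a height function of the kind found in \cite{EMM,BQ}. Given $v$, put $L=3(d+1)v$ and
\[
\hgt(\Lambda)=\max_W\big(-\log\|W\|-Lk(d+1-k)\big).
\]
Here $W$ runs over the primitive subgroups of $\Lambda$, $k\in\{0,\dots,d+1\}$ is its rank, and $\|W\|$ is its covolume. Thus $\hgt\ge0$. If $\varrho$ is the length of a shortest non-zero vector, then $\varrho\ge2^{-\hgt(\Lambda)-dL}$ and $\hgt(\Lambda)\ll1+|\log\varrho|$.

\begin{lemma}\label{height}
Let $\mathcal C\subset G$ be compact, $v$ large, and $|t_j-v|\le v/(4d+4)$ for all $j$. Let $\Lambda\in X$ and $k'\in\mathcal C$, and let $y$ have a $(\lambda,v)$-regular law. Outside an event of probability $O(2^{\lambda-hv/(4d+4)})$,
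\[
\hgt\big(k''g(\mathbf t)u(y)k'\Lambda\big)\le\hgt(\Lambda)\qquad\text{for all }k''\in\mathcal C.
\]
\end{lemma}

\begin{proof}
Each term in the maximum changes by less than $L$. So only proper non-zero subgroups whose term exceeds $\hgt(\Lambda)-L$ matter. There is at most one of each rank. Indeed, for two such subgroups the inequality $\|W\cap W'\|\,\|W+W'\|\le\|W\|\,\|W'\|$ would make the terms of $W\cap W'$ and of the saturation of $W+W'$ add up to more than $2\hgt(\Lambda)$.

Represent such a subgroup, of rank $k$, by a multivector $W$. Write $k'W=e_0\wedge W_0+W_1$ with $W_0,W_1$ in the exterior algebra of $\R^d=\langle e_1,\dots,e_d\rangle$. The component of $u(y)k'W$ in $\bigwedge^k\R^d$ is $y\wedge W_0+W_1$, and $g(\mathbf t)$ expands this space by at least $2^{v/(2d+2)}$. As $k\le d$, some coordinate of $y\wedge W_0+W_1$ is an affine function of $y$ with a coefficient $\gg\|W\|$. Outside an event of the stated probability, its absolute value is at least $2^{-v/(4d+4)}\|W\|$. The covolume of $W$ then increases.
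\end{proof}

If $x=x_0+2^{-\tau}y$ with $y\in[0,1)^d$, Taylor's formula gives
\begin{equation}\label{lin}
\Lambda_{\tau+v}(x)=u\big(O(2^{v-\beta\tau})\big)\,J\,g_vu(y)\,J^{-1}\Lambda_\tau(x_0),
\end{equation}
where $J\in G$ is the positive multiple of $\diag(1,D\Phi(x_0))$. The matrix $J$ stays in a compact set and commutes with $g_t$.

\begin{corollary}\label{nondiv}
For every $\varepsilon>0$, the following hold for all sufficiently small $c>0$.
\begin{enumerate}
\item[(a)] Let $T$ be large, $\sigma$ be $(cT,3T)$-regular, $z$ be $cT$-thick, and $\mathbf t\in\Z^d$ satisfy $|t_j-T|\le T/(8d+8)$. Then $g(\mathbf t)u(x)z$ is $\varepsilon T$-thick outside a set of $\sigma$-measure $O(2^{-cT})$.
\item[(b)] In the setting of Theorem~\ref{T4}, $\Lambda_t(x)$ is $\varepsilon t$-thick outside a set of $\sigma$-measure $O(2^{-ct})$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Write $\mathbf t$ as a sum of $k$ integer vectors $\mathbf t^{(i)}=\mathbf t/k+O(1)$, and put $v=T/k$. At each stage truncate $x$ to the binary digits used so far. Each lattice is obtained from the previous one by a matrix $u(-y')g(\mathbf t^{(i)})u(y)$, where $y,y'\in[0,1)^d$ and the conditional law of $y$ is $(2cT,v)$-regular. By Lemma~\ref{height}, outside a set of the stated measure the height never increases. The shortest vector of the last lattice then has length at least $2^{-O(cT+T/k)}$. Take $k$ large and then $c$ small.

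(b) Make $\sigma$ regular by Lemma~\ref{prune}. Put $v=\lfloor t/k\rfloor$ and start at a time $\tau\equiv t\pmod v$ with $v/\beta\le\tau<v/\beta+v$. At that time the height is $O(v/\beta)$. Now argue as in (a), using \eqref{lin} at each step.
\end{proof}

\subsection{Masses of small boxes}

A symmetric convex body $B\subset\g$ is an \emph{$L$-box} if $B(1.7L)\subset B\subset B(0.9L)$. For large $L$, the Campbell--Hausdorff formula shows that elements of bounded multiples of $L$-boxes satisfy
\begin{equation}\label{BCH}
\exp(\xi)\exp(\xi')=\exp\big(\xi+\xi'+O(2^{-1.8L})\big).
\end{equation}
For a probability measure $m$ on $X$ put $\ell(z,B)=-\log m(Bz)$.

\begin{lemma}\label{box}
Let $L$ be large, $\lambda\ge1$, and let $B,B'$ be $L$-boxes. For all $L$-thick $z$ outside a set of $m$-measure $O(2^{-\lambda})$:
\begin{enumerate}
\item[(i)] $\ell(z,B)\le-\log|B|+\lambda$;
\item[(ii)] if $B\subset B'$, then $0\le\ell(z,B)-\ell(z,B')\le\log(|B'|/|B|)+\lambda$;
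\item[(iii)] $\ell(z,B\cap B')+\ell(z,B+B')\le\ell(z,B)+\ell(z,B')+O(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a set $S$ of $L$-thick points choose a maximal family $w_i$ with the sets $(B/16)w_i$ disjoint. We call this a \emph{$B$-net}. By \eqref{BCH} and comparison of volumes, the sets $(B/4)w_i$ cover $S$ and the sets $(CB)w_i$ have bounded overlap. Also $(B/4)w_i\subset Bw$ for $w\in(B/4)w_i$. So $\int_Sdm(w)/m(Bw)$ is at most the size of the net. This size is $O(1/|B|)$ in general, and $O(|B'|/|B|)$ if $B\subset B'$ and $S\subset B'z$.

The first bound and Markov's inequality give (i). The relation $w\in B'z$ is symmetric, so the second bound and Fubini's theorem give
\[
\int_{L\text{-thick}}\frac{m(B'z)}{m(Bz)}\,dm(z)\ll\frac{|B'|}{|B|},
\]
and hence (ii). For (iii) put $B''=B+B'$ and consider
\[
\int_{L\text{-thick}}\frac{m(Bz)\,m(B'z)}{m((B\cap B')z)\,m((8B'')z)}\,dm(z).
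\]
Write the numerator as an integral over pairs $w,w'$, and integrate first over $z\in Bw\cap B'w'$. For such $z$ we have $w'\in(2B'')w\subset(8B'')z$. By injectivity, all such $z$ lie in one set $(4(B\cap B'))z_0$. The inner integral is therefore $O(1/m((2B'')w))$, and the whole integral is $O(1)$. Markov's inequality and (ii) give (iii).
\end{proof}

By (ii), replacing a box by one that is comparable to it up to a factor $2^{O(\lambda)}$ changes $\ell$ by $O(\lambda)$, with the same kind of exceptional set. We use this without further comment.

\subsection{Bourgain's projection theorem}

Let $\cN(A)$ be the least number of balls of radius $\delta$ covering $A$, and put $\pi_y(\xi_0,\xi_1)=\xi_0-y\xi_1$.

\begin{theorem}[Bourgain \cite{Bo}; see {\cite[Theorem~1]{He}}]\label{Bourgain}
For all $h,\eta\in(0,1]$ there is $\gamma>0$ such that the following holds for small $\delta$. Let $A\subset[-1,1]^2$ be non-empty with $\cN(A)\le\delta^{-2+\eta}$, and let $\nu$ be a probability measure on $[0,1]$. Suppose that
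\[
\cN(A\cap Q)\le\delta^{-\gamma}\varrho^h\cN(A),\qquad\nu(I)\le\delta^{-\gamma}\varrho^h
\]
for all discs $Q$ and intervals $I$ of radius $\varrho\in[\delta,1]$. Then, for all $y$ outside a set of $\nu$-measure at most $\delta^\gamma$, every $A'\subset A$ with $\cN(A')\ge\delta^\gamma\cN(A)$ satisfies $\cN(\pi_yA')\ge\delta^{-\gamma}\cN(A)^{1/2}$.
\end{theorem}

The cited statement fixes the exponent of $\cN(A)$ up to a small error. The form above follows by compactness, since that exponent lies in $[h/2,2-\eta]$.

\section{The generic and special parts}

This section proves the following non-concentration estimate.

\begin{proposition}\label{key}
Let $0<\eta\le1$. There are $\varepsilon_0,c>0$ and, for each large integer $T$, an integer $\omega\in[\varepsilon_0T,T]$ with the following property. Let $\sigma$ be $(cT,3T)$-regular and $z_*\in X$ be $cT$-thick. Let $S_{x_1}\subset X$, $x_1\in[0,1)$, be a measurable family of sets with $m_X(B(\omega)S_{x_1})\le2^{-\eta\omega}$. Then
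\[
\sigma\{x:g_Tu(x)z_*\in S_{x_1}\}\ll2^{-cT/2}.
\]
\end{proposition}

\subsection{Dynamical reformulation}

We use the parameters
\[
s=4\lfloor T/K_5\rfloor,\quad\omega=K_4s,\quad\rho=K_1\omega,\quad R=K_2\rho,\quad n_0=K_3R/s,\quad\lambda=cT.
\]
The $K_i$ are large multiples of $10$, chosen in the following order. First $K_1$ is chosen in terms of $d$. We then put $\eta_1=\eta/(100dK_1)$ and take $\gamma$ from Theorem~\ref{Bourgain} for $h$ and $\eta_1/2$. Next $K_2,K_3,K_4,K_5$ are chosen in turn, each large in terms of the previous constants. Finally $c$ is taken small. Put also
\[
b_0=1.5R,\qquad b_1=1.1\omega,\qquad r=R+\rho-b_1.
\]

An assertion holds \emph{typically} if it fails with probability $O(2^{-\lambda/2})$. The constant here may depend on all the $K_i$. We shall combine only a bounded number of such assertions, independently of $T$. The constants in additive errors such as $O(\lambda)$ or $O(s^2/\rho)$ depend only on $d$ and $h$.

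Put
\[
\sa_t=g(t,t/2,\dots,t/2)=\diag(2^{-t/2},2^{t/2},1,\dots,1),\qquad\sfc_t=g(0,t,\dots,t),
\]
and $k_y=\sa_su(ye_1)$. The matrices $k_y$ lie in the upper left copy of $\SL_2(\R)$, which commutes with $\sfc_t$. For $B\subset\g$ write $B^y=\Ad(k_y)^{-1}B$.

For $j\ge2$ let $N_j=\R E_{j0}+\R E_{j1}$, and let $N=\bigoplus N_j$. Put $N_j(a)=N_j\cap B(a)$ and $N(a)=N\cap B(a)$. The map $\Ad(\sfc_t)$, $t>0$, multiplies $N$ by $2^t$ and does not expand the complementary coordinate subspace $\mathfrak p\subset\g$. Each $N_j$ is invariant under our $\SL_2(\R)$, and
\begin{equation}\label{tube}
N_j(a)^y=\{\xi_0E_{j0}+\xi_1E_{j1}:|\xi_0-y\xi_1|\le2^{-a-s/2},\ |\xi_1|\le2^{-a+s/2}\}.
\end{equation}

Let $x$ have law $\sigma$. For $0\le n\le n_0$ let $I_n$ be the dyadic interval of length $2^{-T+(n_0-n)s}$ containing $x_1$, and let $x_1^{(n)}$ be its left endpoint. Define
\[
Z_n=\sa_{-(n_0-n)s}\,g_T\,u(x_1^{(n)},x_2,\dots,x_d)z_*,\qquad Y_n=\sfc_{-r}Z_n.
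\]
Since $n_0s+r\le T/(8d+8)$, Corollary~\ref{nondiv}(a) shows that typically all the lattices $Z_n$, $Y_n$ and $\sfc_{-\rho}Z_n$ are $\omega$-thick. With $y_n=(x_1^{(n+1)}-x_1^{(n)})/|I_n|$ we have
\[
Z_{n+1}=k_{y_n}Z_n,\qquad Y_{n+1}=k_{y_n}Y_n.
\]
Given $I_n$, the variable $y_n$ is independent of $Z_n$, because $\sigma$ is a product. Its conditional law $\nu$ satisfies
\begin{equation}\label{nu}
\nu(I)\ll2^{2\lambda}|I|^h\qquad\text{for intervals with }|I|\ge2^{-s}.
\end{equation}
Let $\ell_n$ and $\ell_n'$ be the functions $\ell$ attached to the laws of $Y_n$ and of $Z_n$, conditioned on $I_n$. By independence,
\begin{equation}\label{step}
\ell_{n+1}(Y_{n+1},B)=\ell_n(Y_n,B^{y_n}),\qquad\ell'_{n+1}(Z_{n+1},B)=\ell'_n(Z_n,B^{y_n}).
\end{equation}

Put $\Pi=N(R)+B(b_0)$ and $\Pi'=N(R+\rho)+B(b_0)$. The \textbf{generic part} is the set of $x$ such that, for some $n<n_0$,
\begin{equation}\label{generic}
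\ell_n(Y_n,\Pi')-\ell_n(Y_n,\Pi)\ge(\dim N-6d\eta_1)\rho.
\end{equation}
Its complement is the \textbf{special part}.

\subsection{The effect of one step}

Call $y,y'\in[0,1]$ \emph{separated} if $|y-y'|\ge2^{-3\lambda/h}$. By \eqref{nu}, the other pairs have $\nu\times\nu$-measure $O(2^{-\lambda})$. The Cauchy--Schwarz inequality then gives the following \emph{two-point principle}. Suppose that for each separated pair we have $F(z,y)+F(z,y')\ge0$ for all thick $z$ outside a set of $m$-measure $O(2^{-\lambda})$. Then the pairs $(z,y)$ with $z$ thick and $F(z,y)<0$ have $m\times\nu$-measure $O(2^{-\lambda/2})$.

We shall average over the finite sets of scales
\[
\cA=(R,R+\rho)\cap\tfrac s2\Z,\qquad\cB=[b_0,1.6R]\cap\tfrac s4\Z,\qquad\cB'=[\omega,b_1]\cap\tfrac s4\Z.
\]

\begin{lemma}\label{noloss}
Typically, with $y=y_n$ and for each $j\ge2$,
\begin{align}
\avg_{b\in\cB'}\ell_n'(Z_n,B(b)^y)&\ge\avg_{b\in\cB'}\ell_n'(Z_n,B(b))-O(s^2/\omega+\lambda),\label{noloss1}\\
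\avg_{b\in\cB}\ell_n(Y_n,N_j(R)+B(b)^y)&\ge\avg_{b\in\cB}\ell_n(Y_n,N_j(R)+B(b))-O(s^2/R+\lambda).\label{noloss2}
\end{align}
\end{lemma}

\begin{proof}
Let $(P,L)$ be $(\{0\},\omega)$ in the first case and $(N_j(R),R)$ in the second. Write $\ell$ and $z$ for the relevant function and point. All bodies below are $L$-boxes.

Take separated $y,y'$, and put $\tau=y'-y$ and $k=(I+\tau^{-1}E_{01})u(ye_1)$. In $\SL_2(\R)$,
\[
k_y=\begin{pmatrix}1&-2^{-s}/\tau\\0&1\end{pmatrix}\sa_sk,\qquad
k_{y'}=\begin{pmatrix}2^{-s}&-1/\tau\\\tau&0\end{pmatrix}\sa_{-s}k.
\]
The two displayed matrices and $k$ have norm $2^{O(\lambda)}$.

Write $\g=\bigoplus\g_w$, where $w\in\{0,\pm\frac12,\pm1\}$ and $\Ad(\sa_s)$ acts on $\g_w$ by $2^{ws}$. For a real function $\phi$ of $w$ put $B[\phi]=\sum_w\g_w\cap B(\phi(w))$, and
\[
F(\phi)=\avg_b\ell\big(z,\Ad(k)^{-1}(P+B[b+\phi])\big),\qquad H(\phi)=F(\phi)+F(-\phi).
\]
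Let $\phi_0(w)=sw$. Up to $O(\lambda)$, the left hand sides for $y$ and $y'$ equal $F(\phi_0)$ and $F(-\phi_0)$, and the average on the right equals $F(0)$. By the two-point principle it is enough to show that $H(\phi_0)\ge H(0)-O(s^2/L+\lambda)$.

We use a folding argument from discrete convex analysis, compare \cite{Mu}. Let $|\phi|\le s$. Lemma~\ref{box}(iii) gives
\[
H(\phi)\ge H(|\phi|)-O(\lambda).
\]
For a constant $e\in\{s/4,s/2\}$ we also have
\[
H(\phi-e)=H(\phi)+O(s^2/L+\lambda).
\]
Indeed, the two averages in $H$ are shifted in opposite directions. So, at each end of the range of $b$, at most two terms are added and equally many are removed. Terms at the same end differ by $O(s+\lambda)$, by Lemma~\ref{box}(ii), and there are $\asymp L/s$ values of $b$.

Starting from $\phi_0$, take the absolute value and subtract $s/2$. Then take the absolute value and subtract $s/4$, twice. The successive sets of values are $\{0,\pm s/2\}$, $\{\pm s/4\}$ and $\{0\}$. This proves the required bound.
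\end{proof}

For $j\ge2$, $a\in\cA$, $b\in\cB$ and $0\le v\le s$ put
\[
P_v=N_j(a-s/2+v)+B(b),\qquad Q_y=N_j(a)^y+B(b).
\]
We call $(j,a,b)$ \emph{deficient} at step $n$ if $\ell_n(Y_n,P_s)-\ell_n(Y_n,P_0)\le(2-\eta_1)s$.

\begin{lemma}\label{gain}
Typically, the difference
\[
\ell_n(Y_n,Q_{y_n})-\tfrac12\big(\ell_n(Y_n,P_0)+\ell_n(Y_n,P_s)\big)
\]
is at least $-O(\lambda)$, and is at least $\gamma s/2$ if $(j,a,b)$ is deficient.
\end{lemma}

\begin{proof}
Fix $I_n$ and let $m$ be the conditional law of $Y_n$. For separated $y,y'$, \eqref{tube} shows that $Q_y\cap Q_{y'}$ and $Q_y+Q_{y'}$ are comparable to $P_s$ and $P_0$ up to a factor $2^{O(\lambda)}$. The first assertion follows from Lemma~\ref{box}(iii) and the two-point principle.

For the second assertion we use the randomness of $x_j$. Fix the other coordinates and let $x_j$ run over a dyadic interval of suitable length. Then $Y_n$ runs along an arc $\{\exp(eE_{j0})w:0\le e<2^{-a+s/2}\}$. So $m$ is an average of measures on such arcs. By regularity, each of them gives mass $O(2^{2\lambda-hv})$ to subarcs of relative length $O(2^{-v})$. Let $z$ be $R$-thick. An arc that meets $(CP_v)z$ meets it within such a subarc, and is contained in $(C'P_0)z$ for a larger constant $C'$. Hence
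\begin{equation}\label{source}
m((CP_v)z)\ll2^{2\lambda-hv}m((C'P_0)z)\qquad(0\le v\le s).
\end{equation}

Let $E$ be the set of pairs $(z,y)$ at which the second assertion fails, with $z$ being $R$-thick, $\ell_n(z,P_s)\ll R$, and $m((C'P_0)z)\le2^{O(\lambda)}m(P_0z)$. These three conditions hold typically. Suppose that $(m\times\nu)(E)\ge2^{-\lambda}$.

Split $E$ into $O(R^2)$ classes according to the dyadic sizes of $m(P_0z)$ and $m(P_sz)$. On one class, of measure at least $2^{-2\lambda}$, we have $m(P_0z)\asymp M_0$ and $m(P_sz)\asymp M_1$. A $P_0$-net in its projection to $X$ has $O(1/M_0)$ points. So for some point $z_0$ of this net, the part $E_0$ of the class lying over $P_0z_0$ has measure $\gg2^{-2\lambda}M_0$.

For $z=\exp(\xi)z_0\in P_0z_0$ let $\zeta(z)\in[-1,1]^2$ be the $N_j$-component of $\xi$ multiplied by $2^{a-s/2-1}$. Put
\[
\delta=2^{-s},\qquad A_y=\{\zeta(z):(z,y)\in E_0\},\qquad A=\bigcup_yA_y.
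\]
By \eqref{BCH}, points whose images are $C\delta$-separated have disjoint sets $P_sz$. Conversely, the points lying over a disc of radius $\delta$ have a $P_s$-net of bounded size. Together with \eqref{source}, this gives
\[
\cN(A)=2^{O(\lambda)}M_0/M_1,\qquad\cN(A\cap Q)\le2^{O(\lambda)}\varrho^hM_0/M_1
\]
for discs $Q$ of radius $\varrho\in[\delta,1]$. It also gives $\cN(A_y)\gg2^{-2\lambda}M_0/M_1$ for a set of $y$ of $\nu$-measure $\gg2^{-2\lambda}$. Deficiency implies that $\cN(A)\le\delta^{-2+\eta_1/2}$.

By \eqref{tube}, points whose values of $\pi_y\circ\zeta$ are $C\delta$-separated have disjoint sets $Q_yz$. These sets lie in $(CP_0)z_0$. For $(z,y)\in E_0$ their masses are $\gg2^{-\gamma s/2}(M_0M_1)^{1/2}$. Therefore
\[
\cN(\pi_yA_y)\le2^{O(\lambda)}\delta^{-\gamma/2}\cN(A)^{1/2}.
\]
Since $\lambda/s$ is small in terms of $\gamma$, this and \eqref{nu} contradict Theorem~\ref{Bourgain}.
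\end{proof}

\subsection{The measure of the special part}

\begin{lemma}\label{special}
Typically, $x$ lies in the generic part.
\end{lemma}

\begin{proof}
Fix $j\ge2$ and $n$. Write $\ell(B)=\ell_n(Y_n,B)$ and $y=y_n$. For symmetric convex sets $Q\subset2N_j(R)$ and $R$-boxes $W$ put
\[
\Delta(Q,W)=\ell(Q+W)-\ell(N_j(R)+W).
\]
Suppose that $W\subset CW'$ and $W'\cap N_j\subset CQ$. Then the intersection of $Q+W'$ and $N_j(R)+W$ is comparable to $Q+W$, and their sum is comparable to $N_j(R)+W'$. By Lemma~\ref{box}(iii), typically
\begin{equation}\label{mono}
\Delta(Q,W')\ge\Delta(Q,W)-O(\lambda).
\end{equation}

Define $F_{j,n}=\avg_{a\in\cA,b\in\cB}\ell_n(Y_n,N_j(a)+B(b))$. By \eqref{step},
\[
F_{j,n+1}=\avg_b\ell(N_j(R)+B(b)^y)+\avg_{a,b}\Delta(N_j(a)^y,B(b)^y).
\]
Apply \eqref{noloss2} to the first average. In the second, \eqref{mono} lets us replace $B(b)^y$ by $B(b+s)$. By Lemma~\ref{box}(ii) each term is $O(\rho)$, so we may then replace $B(b+s)$ by $B(b)$ at a cost of $O(s\rho/R)$. Thus
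\[
F_{j,n+1}\ge\avg_{a,b}\ell(Q_y)-O(s\rho/R+\lambda).
\]
For fixed $b$, the sum over $a$ of $\frac12(\ell(P_0)+\ell(P_s))-\ell(P_{s/2})$ telescopes, and is $O(s+\lambda)$ by Lemma~\ref{box}(ii). Let $p_{j,n}$ be the proportion of pairs $(a,b)$ for which $(j,a,b)$ is deficient. Lemma~\ref{gain} now gives
\[
F_{j,n+1}\ge F_{j,n}+\tfrac12\gamma sp_{j,n}-O(s^2/\rho+s\rho/R+\lambda).
\]
By the choice of $K_2$, $K_4$ and $c$, the error is at most $\gamma\eta_1s/(4d)$. So $\sum_jF_{j,n}$ increases by at least $\gamma\eta_1s/4$ whenever some $p_{j,n}$ exceeds $\eta_1$. By Lemma~\ref{box}(i), typically $0\le F_{j,n}\ll R$. Since $n_0s=K_3R$ with $K_3$ large, there is $n<n_0$ such that $p_{j,n}\le\eta_1$ for all $j$.

For this $n$ and each $j$, choose $b$ for which at most a proportion $\eta_1$ of the $a\in\cA$ are deficient. Tile $[R,R+\rho]$ by $\rho/s$ intervals $[a-s/2,a+s/2]$. At most $2\eta_1\rho/s$ of them are deficient, so
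\[
\Delta(N_j(R+\rho),B(b))\ge(1-2\eta_1)(2-\eta_1)\rho\ge(2-5\eta_1)\rho.
\]
Pass from $\Pi$ to $\Pi'$ by shrinking one $N_j$ at a time. At each stage apply \eqref{mono} with $W=B(b)$ and $W'=B(b_0)+\sum_{i\ne j}N_i(a_i)$, where $a_i\in\{R,R+\rho\}$. Summing over $j$ gives \eqref{generic}.
\end{proof}

\subsection{The distribution of the generic part}

\begin{lemma}\label{seed}
Typically, \eqref{generic} implies that $\ell_n'(Z_n,B(b_1))\ge(D-\eta/8)b_1$.
\end{lemma}

\begin{proof}
Fix $n$ and $I_n$, and let $m$ be the conditional law of $Y_n$. Let $S$ be the set of $\omega$-thick $w$ with $\ell_n'(w,B(b_1))<(D-\eta/8)b_1$. A $B(b_1)$-net in $S$ has $O(2^{(D-\eta/8)b_1})$ points, so
\begin{equation}\label{Ssmall}
m_X\big((CB(b_1))S\big)\ll2^{-\eta b_1/8}.
\end{equation}
Let $E$ be the set of values $z$ of $Y_n$ for which \eqref{generic} holds, $\sfc_rz\in S$, and both $z$ and $\sfc_{r-\rho}z$ are $\omega$-thick. It suffices to prove that $m(E)\ll2^{-\eta\omega/20}$.

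Fix $z_0\in E$ and take a $\Pi'$-net $z_1,\dots,z_k$ in $E\cap\Pi z_0$. Write $z_i=\exp(\xi_i+O(2^{-b_0}))z_0$ with $\xi_i\in N(R)$. The $\xi_i$ are $\gg2^{-R-\rho}$ apart. Put
\[
\Xi=\bigcup_i\big(\xi_i+N(R+\rho)\big),\qquad
U=\exp(\mathfrak p\cap B(b_1))\,\sfc_{r-\rho}\exp(\Xi)z_0.
\]
As $r-\rho=R-b_1$, the set $U$ lies in $(CB(b_1))\sfc_{r-\rho}z_0$. By thickness,
\[
m_X(U)\gg k\,2^{-\rho\dim N-Db_1}.
\]
Also $\Ad(\sfc_r)\Pi'\subset2B(b_1)$, and $\sfc_\rho$ does not expand $\mathfrak p$. Hence $\sfc_\rho U\subset(CB(b_1))S$. By \eqref{mix2} and \eqref{Ssmall},
\[
m_X(U)\ll2^{-Db_1-\eta b_1/8}+2^{Cb_1}\|\sfc_\rho\|^{-\kappa}\ll2^{-Db_1-\eta b_1/8},
\]
provided that $K_1=\rho/\omega$ is large in terms of $d$. Thus $k\ll2^{\rho\dim N-\eta b_1/8}$.

The sets $\Pi'z_i$ cover $E\cap\Pi z_0$. By \eqref{generic}, each has mass at most $2^{-(\dim N-6d\eta_1)\rho}m((4\Pi)z_0)$. Since $6d\eta_1\rho=0.06\,\eta\omega$, we obtain
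\[
m(E\cap\Pi z_0)\ll2^{-\eta\omega/20}m((4\Pi)z_0).
\]
Summing over a $\Pi$-net in $E$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
By Lemmas~\ref{special}, \ref{seed} and \ref{box}(ii), typically there is $n<n_0$ with
\[
\ell_n'(Z_n,B(b))\ge Db-\eta b_1/8-O(\lambda)\qquad\text{for all }b\in\cB'.
\]
By \eqref{step} and \eqref{noloss1}, the remaining steps lower the average over $\cB'$ by at most
\[
O\big(n_0(s^2/\omega+\lambda)\big)=O(K_1K_2K_3\,\omega/K_4+n_0\lambda)\le\eta\omega/4.
\]
So typically $Z_{n_0}$ is $\omega$-thick and, for some $b\in\cB'$,
\begin{equation}\label{light}
\ell'_{n_0}(Z_{n_0},B(b))\ge Db-\eta\omega/2.
\end{equation}

Fix $x_1$ and $b$. Then $g_Tu(x)z_*=u(ye_1)Z_{n_0}$, where $y\in[0,1)$ depends only on $x_1$. The law of $Z_{n_0}$ given $x_1$ is its law given $I_{n_0}$. Take a $B(b)$-net in the set of $\omega$-thick points of $u(-ye_1)S_{x_1}$ that satisfy \eqref{light}. Since $b\ge\omega$, the hypothesis on $S_{x_1}$ shows that the net has $O(2^{Db-\eta\omega})$ points. By \eqref{light}, that set has conditional probability $O(2^{-\eta\omega/2})$. It remains to sum over $b$ and integrate over $x_1$.
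\end{proof}

\section{Proof of Theorem~\ref{T4}}

\subsection{Equidistribution}

\begin{lemma}\label{local}
There is $c>0$ with the following property. If $\sigma$ is $(cT,3T)$-regular, $z$ is $cT$-thick, $\|\varphi\|_{\infty,l}\le1$ and $\int\varphi\,dm_X=0$, then
\[
\int\varphi(g_Tu(x)z)\,d\sigma(x)\ll2^{-cT/2}.
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{key} with $\eta=\min(h,\kappa)/40$, and put $v=\lfloor\omega/4\rfloor$. Let $I$ be the dyadic interval of length $2^{v-T}$ containing $x_1$, and define
\[
\varphi_{x_1}(w)=\frac1{\sigma_1(I)}\int_I\varphi\big(u(2^T(y-x_1)e_1)w\big)\,d\sigma_1(y).
\]
The integral to be estimated equals $\int\varphi_{x_1}(g_Tu(x)z)\,d\sigma(x)$. Expand the square of $\varphi_{x_1}$. Use regularity for the pairs with $2^T|y-y'|\le2^{v/2}$, and \eqref{mix} for the others. For small $c$ this gives
\[
\int\varphi_{x_1}^2\,dm_X\ll2^{2cT-hv/2}+2^{-\kappa v/2}\ll2^{-4\eta\omega}.
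\]
On a set $B(\omega)w$, the function $\varphi_{x_1}$ varies by $O(2^{2v-\omega})=O(2^{-\omega/2})$. By Chebyshev's inequality, the sets $S_{x_1}=\{|\varphi_{x_1}|>2\cdot2^{-\eta\omega}\}$ therefore satisfy the hypothesis of Proposition~\ref{key}, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(a)]
Let $0<\varepsilon\le\beta/4$, $T=\lfloor\varepsilon t\rfloor$ and $\tau=t-T$. Consider the dyadic cubes of side $2^{-\tau}$, with corners $x_0$. By Lemma~\ref{prune} we may assume, with an exponentially small error, that the rescaled conditional measures on these cubes are $(cT,3T)$-regular. By Corollary~\ref{nondiv}(b), the lattice $z=J^{-1}\Lambda_\tau(x_0)$ is $cT$-thick except for cubes of exponentially small total mass. By \eqref{lin},
\begin{equation}\label{lin2}
\Lambda_t(x_0+2^{-\tau}y)=u\big(O(2^{-\beta t/2})\big)\,J\,g_Tu(y)z.
\end{equation}
Apply Lemma~\ref{local} to $w\mapsto\varphi(Jw)$ on each remaining cube. We obtain $c(\varepsilon)>0$ such that
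\begin{equation}\label{cond}
\int F(x)\,\varphi(\Lambda_t(x))\,d\sigma(x)\ll_\varepsilon2^{-c(\varepsilon)t}
\end{equation}
for every function $F$ with $|F|\le1$ that is constant on these cubes.

Put $c_1=c(\beta/4)$ and fix $\varepsilon=\min(\beta/4,c_1/(4l))$. Suppose first that $t-t'\le2\varepsilon t$. The function $w\mapsto\varphi'(g_{t'-t}w)\varphi(w)$ has norm $O(2^{c_1t/2})$. Subtract its mean and apply \eqref{cond} with $F=1$ and the parameter $\beta/4$. This gives the required estimate.

Now suppose that $t-t'>2\varepsilon t$. Then $\varphi'(\Lambda_{t'}(x))$ varies by $O(2^{-\varepsilon t})$ on each cube associated with $\varepsilon$. So the integral with respect to $\sigma$ is exponentially small by \eqref{cond}. The integral with respect to $m_X$ is exponentially small by \eqref{mix}.
\end{proof}

\subsection{Bounded trajectories}

We need the following standard estimate.

\begin{lemma}\label{escape}
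For every compact $\cK\subset X$ there is $\eta\in(0,1]$ such that, for all large $n$,
\[
m_X\{w:g_iw\in\cK\text{ for }i=0,\dots,n\}\le2^{-\eta n}.
\]
\end{lemma}

\begin{proof}
Every lattice $w$ in the compact set $\cK_1=u([-1,1]^d)\cK$ contains a vector $(q,-qy)$ with $0<q\ll1$ and $y\in[0,1)^d$. Then $g_Lu(y)w$ has a vector of length $O(2^{-dL/(d+1)})$. Fix a large integer $L$. It follows that $g_Lu(y')w\notin\cK$ for all $y'$ in at least one dyadic cube of side $2^{-L}$.

Now let $w\in X$ be arbitrary. If $g_{iL}u(y)w\in\cK$ at some point of a dyadic cube of side $2^{-iL}$, then its value at the corner lies in $\cK_1$. By induction, the set of $y\in[0,1)^d$ with $g_{iL}u(y)w\in\cK$ for $i=0,\dots,k$ has Lebesgue measure at most $(1-2^{-dL})^k$. Integrate over $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(b)]
Use the cubes above with $\varepsilon=\beta/4$. By \eqref{lin2}, if $\Lambda_{t+i}(x)\in\cK$ for $0\le i\le T$, then $g_ig_Tu(y)z\in\cK'$ for these $i$, where the compact set $\cK'$ depends only on $\cK$ and $\Phi$. Take $\eta$ from Lemma~\ref{escape} for the set $B(0)\cK'$, and then $\omega\le T$ from Proposition~\ref{key}. Put
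\[
S=\{w:g_iw\in\cK'\text{ for }i=0,\dots,\omega\}.
\]
Since $\Ad(g_i)B(\omega)\subset B(0)$ for $0\le i\le\omega$, we have $m_X(B(\omega)S)\le2^{-\eta\omega}$. As in part (a), Lemma~\ref{prune} and Corollary~\ref{nondiv}(b) supply the regularity and thickness needed in Proposition~\ref{key}, up to an exponentially small error. Applying that proposition on each cube with $S_{x_1}=S$ proves the theorem.
\end{proof}

\end{document}
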